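\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\epsilon}{\varepsilon}

\title[Orthogonal exponentials on convex bodies]{Orthogonal exponentials on algebraic and analytic convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the number of mutually orthogonal exponentials on a symmetric convex body in $\R^d$, $d\ge2$, whose boundary is smooth, positively curved and semialgebraic. The bound depends only on the body. This gives a uniform version of a finiteness theorem of Iosevich and Rudnev, valid also in the dimensions $d\equiv1\pmod 4$ where their theorem has exceptions. We show that in every dimension the bound fails if the boundary is only assumed to be real analytic.
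\end{abstract}

\maketitle

\section{Introduction}
We will show that the Iosevich--Rudnev theorem on orthogonal exponentials has a uniform version for algebraic convex bodies, and has none for analytic ones. Throughout, $d\ge2$. By an \emph{oval} we mean a convex body $K\subset\R^d$, symmetric about the origin, whose boundary is $C^\infty$ with everywhere positive Gaussian curvature. Put
\[
\hat K(\xi)=\int_K e^{i\langle \xi,x\rangle}\,dx .
\]
We call a set $\Lambda\subset\R^d$ \emph{orthogonal} for $K$ if the functions $e^{i\langle X,\cdot\rangle}$ with $X\in\Lambda$ are mutually orthogonal in $L^2(K)$. This means that $\hat K(X-X')=0$ for all distinct $X,X'$ in $\Lambda$.

\begin{thm}\label{main}
Suppose that $K$ is a semialgebraic oval in $\R^d$. There is a constant $c_K$, depending only on $K$, such that every orthogonal set for $K$ has at most $c_K$ elements.
\end{thm}

This applies for instance to ellipsoids and to the body $\sum(x_i^2+x_i^4)\le1$. The proof uses compactness and gives no value for $c_K$. The statement is of course false for $d=1$.

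The subject goes back to Fuglede \cite{Fuglede74}, who later proved that every orthogonal set for a ball is finite \cite{Fuglede01}. Iosevich and Rudnev \cite{IR} proved finiteness for all ovals when $d\not\equiv1\pmod4$. For $d\equiv1\pmod4$ they showed that an infinite orthogonal set must lie on a line, and gave ovals of revolution for which such sets exist. These theorems leave open whether the size of an orthogonal set is bounded in terms of the body. For the disk that question is recorded by Iosevich and Kolountzakis \cite{IK}. Improving on work of Iosevich and Jaming \cite{IJ}, they bounded the size by a multiple of the least distance in the set, and the number of elements in a disk of radius $R$ by $O(R^{2/3})$. Zakharov \cite{Zakharov} lowered the exponent to $3/5+\epsilon$. Theorem \ref{main} gives a positive answer for all semialgebraic ovals. It also shows that no oval with an infinite orthogonal set is semialgebraic.

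For general ovals the answer is negative.

\begin{thm}\label{analytic}
For each $d\ge2$ there is an oval in $\R^d$ with real analytic boundary which has orthogonal sets of every finite size. It can be taken arbitrarily close to the unit ball.
\end{thm}

The zeros of $\hat K$ lie on a sequence of hypersurfaces, so each pair of points in an orthogonal set determines an index. Fixing $d+1$ of the points and varying another, we obtain lattice points on a transcendental hypersurface. This is very close to an algebraic one, and when the distances have roughly the same size the determinant method of Bombieri and Pila \cite{BP} puts all the lattice points on a single algebraic hypersurface of bounded degree. As in the work of Pila and Wilkie \cite{PW} we then reduce the dimension until a functional relation appears, which we exclude by a transcendence argument. We do this over a valued field. For earlier non-archimedean forms of the method see Cluckers, Comte and Loeser \cite{CCL} and Binyamini, Cluckers and Novikov \cite{BCN}. When the distances have very different sizes we use instead a geometric argument, which develops that of Iosevich and Rudnev.

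We construct the polynomial in Section \ref{polynomials} and prove the transcendence statement in Section \ref{rays}. Sections \ref{onescale} and \ref{manyscales} treat the two kinds of set, and Theorem \ref{main} is deduced at the end of the second of these. The last section, on Theorem \ref{analytic}, can be read on its own. Until then $K$ is a fixed semialgebraic oval. A Nash function is a semialgebraic $C^\infty$ function, and our reference for these is \cite{BCR}. Over $\R$ they are analytic.

\section{Polynomials for zeros of the Fourier transform}\label{polynomials}
Let $h(\xi)=\max_{x\in K}\langle\xi,x\rangle$. This is an even Nash function on $\R^d\setminus\{0\}$. For a zero $\xi$ of $\hat K$, let $n(\xi)$ be an element of $\frac{d-1}4+\Z$ nearest to $h(\xi)/\pi$.

Given a unit vector $v$, put $p=h(v)$ and $\nu=(d-1)/2$, and let $A(x)$ be the $(d-1)$-dimensional volume of the section of $K$ by the hyperplane $\langle v,\cdot\rangle=x$. The function $A$ is even and is analytic on $(-p,p)$. By the Morse lemma we have, for small $u>0$,
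\[
A(p-u)=u^\nu G(u),\qquad G(u)=\sum_{l\ge0}c_lu^l,
\]
where the series converges and $c_0>0$. Define a formal series
\begin{equation}\label{W}
W_v(z)=\sum_{l\ge0}a_l(v)z^l,\qquad a_l(v)=\frac{c_l\Gamma(\nu+l+1)}{c_0\Gamma(\nu+1)},
\end{equation}
and define real numbers $\theta_l(v)$ by $\theta_0(v)=h(v)$ and
\begin{equation}\label{theta}
\sum_{l\ge1}\theta_l(v)r^{1-2l}=\frac1{2i}\log\frac{W_v(1/ir)}{W_v(-1/ir)} .
\end{equation}
We extend $a_l$ and $\theta_l$ to $\R^d\setminus\{0\}$ as positively homogeneous functions of degrees $-l$ and $1-2l$. They are even.

\begin{lemma}\label{phase}
The $\theta_l$ are Nash functions with the following properties.
\begin{itemize}
\item[(a)] For each $m\ge1$ and all zeros $\xi$ of $\hat K$,
\[
\pi n(\xi)=\sum_{l<m}\theta_l(\xi)+O_m(|\xi|^{1-2m}).
\]
\item[(b)] There are a constant $c$ and a finite set $\mathcal G$ of quotients of Nash functions on the half-space $\xi_d>0$ such that each $\theta_l$ is there a polynomial of degree at most $c(l+1)$ in the elements of $\mathcal G$.
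\end{itemize}
\end{lemma}
\begin{proof}
We have $\hat K(rv)=\int_{-p}^pe^{irx}A(x)\,dx$. Expanding at the endpoints \cite[Section 2.8]{Erdelyi} gives
\begin{equation}\label{expansion}
\hat K(rv)\sim 2c_0\Gamma(\nu+1)r^{-\nu-1}\Re\left(e^{i(rp-\pi(d+1)/4)}W_v(1/ir)\right).
\end{equation}
Stationary phase on $\partial K$ gives the same expansion and shows that it is uniform in $v$. Since \eqref{theta} is the formal argument of $W_v(1/ir)$, part (a) follows.

Stationary phase also gives formulas for the $a_l$. Suppose that $\xi=(\xi',\xi_d)$ with $\xi_d>0$, and write the upper half of $\partial K$ as the graph of a Nash function $f(y)$. By the divergence theorem the relevant integral has phase $\langle\xi',y\rangle+\xi_df(y)$ and amplitude $1/i\xi_d$. The critical point $y(\xi)$ is a Nash function of $\xi$. By \cite[Theorem 7.7.5]{Hormander}, $\xi_d^la_l(\xi)$ is a linear combination of products, evaluated at $y(\xi)$, of at most $3l$ entries of the inverse Hessian of $f$ and of derivatives of $f$ whose orders add up to at most $6l$. The same holds for the other coordinate half-spaces, so the $a_l$ and $\theta_l$ are Nash.

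Let $P(y,T)$ be the minimal polynomial of $f$. The algebra generated by $y$, $f$ and $1/(\partial_TP)(y,f)$ is closed under differentiation, and each differentiation raises the degree in these generators by a bounded amount. So $a_l$ has degree $O(l)$ in a fixed finite set of functions. For $l\ge1$, $\theta_l$ is a linear combination of products $a_{l_1}\cdots a_{l_s}$ with $l_1+\dots+l_s=2l-1$. Adding $h$ to our set gives (b).
\end{proof}

\begin{propn}\label{aux}
There are constants $L$ and $R_0$ with the following property. If $R\ge R_0$ and $P_1,\dots,P_{d+1}\in\R^d$ then there is a nonzero real polynomial $F$ of degree at most $L$ such that
\[
F(\pi n(X-P_1),\dots,\pi n(X-P_{d+1}))=0
\]
for every $X$ which satisfies $\hat K(X-P_i)=0$ and $R\le|X-P_i|\le R^2$ for all $i$.
\end{propn}
\begin{proof}
There are $D=\binom{L+d+1}{d+1}$ monomials of degree at most $L$ in $d+1$ variables. Take any points $X_1,\dots,X_D$ as in the statement and let
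\[
\Delta=\det\Big(\prod_i(\pi n(X_b-P_i))^{\alpha_i}\Big)_{b\le D,\ |\alpha|\le L}.
\]
It is enough to show that $\Delta=0$. Expand each factor by Lemma \ref{phase}(a) with $m=3L$, and let $\phi_\alpha(X,P)$ be the sum of those resulting products $\prod_e\theta_{l_e}(X-P_{i_e})$ in which $\sum l_e<3L$. As $\theta_l(X_b-P_i)=O(R^{2-2l})$, the entries of our matrix have the form
\[
\phi_\alpha(X_b,P)+O_L(R^{-4L}),\qquad\text{with }\phi_\alpha(X_b,P)=O_L(R^{2L}).
\]

For the moment regard $X$ and $P=(P_1,\dots,P_{d+1})$ as variables. By Lemma \ref{phase}(b) each $\phi_\alpha$ has degree at most $4cL$ in the functions $g(X-P_i)$, $g\in\mathcal G$. These are algebraic over $\R(P,X)$, so they generate a domain of dimension at most $d$ over $\R(P)$. Hence the $\phi_\alpha$ span a space of dimension at most $c'L^d$ over $\R(P)$, with $c'$ independent of $L$. Fix $L$ so large that $c'L^d\le D/2$. Then the minors of $(\phi_\alpha(X_b,P))$ of size greater than $D/2$ vanish on a nonempty open set of $(X_1,\dots,X_D,P)$. By analyticity they vanish on the connected set where $X_b\ne P_i$ for all $b$ and $i$.

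Expanding $\Delta$ by multilinearity in its columns, we now get
\[
\Delta=O\big(R^{2L\cdot D/2}R^{-4L\cdot D/2}\big)=O(R^{-LD}).
\]
But $\Delta$ is a fixed power of $\pi$ times an element of $4^{-LD}\Z$. So $\Delta=0$ when $R$ is large.
\end{proof}

\section{Transcendence along rays}\label{rays}
The argument in this section is related to Newton's proof that the area cut from an oval by a line is not an algebraic function of the line (see \cite{AV}).

\begin{propn}\label{transcendence}
Let $\kappa$ be a real closed field containing $\R$ and let $v\in\kappa^d$ be nonzero. Then the series
\[
\vartheta_v(s)=\sum_{l\ge0}\theta_l(v)s^{2l-1}\in\kappa((s))
\]
is transcendental over $\kappa(s)$.
\end{propn}

We will use the regularity of the Gauss--Manin connection \cite[Th\'eor\`eme II.7.9]{Deligne} in the following form. Given a nonconstant regular function $x$ on a smooth complex variety, integrate an algebraic form, of top degree on the fibres, over a continuously varying family of cycles in the fibres. The result satisfies a nonzero linear differential equation over $\C(x)$ with only regular singular points.

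\begin{proof}
The existence of a relation of given degree is equivalent to the vanishing at $v$ of all maximal minors of a matrix with finitely many columns, whose entries are polynomials in the $\theta_l$. The ring of Nash functions on $\R^d\setminus\{0\}$ is Noetherian \cite[Section 8.7]{BCR}, so finitely many minors suffice. By the Tarski--Seidenberg principle we may therefore assume that $\kappa=\R$. We may also assume that $v$ is the first coordinate vector.

By Stokes' theorem $A(x)$ is the integral of $x_2\,dx_3\wedge\dots\wedge dx_d$ over $\partial K\cap\{x_1=x\}$. By the Artin--Mazur theorem \cite[Section 8.4]{BCR}, $\partial K$ is the diffeomorphic image, under a polynomial map, of an open set of real points of a smooth variety. So $A$ satisfies an equation with regular singular points. In particular it continues analytically along every path avoiding a certain finite set, and each branch has polynomial growth in sectors at infinity. The same is then true of
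\[
g_\pm(u)=u^\nu G(\pm u).
\]

Suppose that $\vartheta_v$ is algebraic. By \eqref{theta}, the power series $\beta(z)=\log(W_v(-z)/W_v(z))$ is then algebraic, and so convergent. We first show that $\beta=0$. Write $e^{\beta(z)}=1+\sum_{j\ge1}m_jz^j$. The function $E(u)=\sum_{j\ge1}m_ju^{j-1}/(j-1)!$ is entire of exponential type. By \eqref{W}, the identity $W_v(-z)=e^{\beta(z)}W_v(z)$ says that
\[
g_-(u)=g_+(u)+\int_0^uE(u-w)g_+(w)\,dw
\]
for small $u$. This persists along any ray from $0$ which avoids the other singular points of $g_\pm$. Let $F_\pm(\zeta)=\int e^{-\zeta u}g_\pm(u)\,du$, taken along such a ray. These functions are not identically zero, and in some half-plane
\begin{equation}\label{laplace}
F_-(\zeta)=e^{b(\zeta)}F_+(\zeta),\qquad\text{where } b(\zeta)=\beta(1/\zeta).
\end{equation}
Rotating the part of the contour outside a large disk, we see that $F_\pm$ continue holomorphically to the Riemann surface of $\log\zeta$. In each sector of bounded opening on this surface they are $O(|\zeta|^{-N})$ as $\zeta\to0$, for some $N$.

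By \eqref{laplace}, $b'$ continues to this surface as the logarithmic derivative of $F_-/F_+$. A pole of $b'$ would be simple, and would give the algebraic function $b$ a logarithmic singularity. So $b$ is holomorphic on the whole surface. It is single-valued and bounded near infinity, and therefore is a polynomial in $1/\zeta$. If it is not constant then $\Re b(\zeta)\le-c/|\zeta|$ as $\zeta\to0$ along some ray, with $c>0$. Take a sector of opening $2\pi$ bisected by this ray, and let $w$ be the multiple of $\zeta^{-1/2}$ by a number of modulus one which is positive on the ray. Then $\zeta^NF_-$ is bounded and holomorphic for $\Re w>1$, and by \eqref{laplace} it is $O(e^{-cw^2})$ for real $w$. By the Phragm\'en--Lindel\"of principle it vanishes identically, which is absurd. So $b$ is constant, and $\beta=\beta(0)=0$.

Thus $W_v$ is even, and so is $G$. It follows that $A(x)^2$, which equals $(p-x)^{d-1}G(p-x)^2$ near $p$, is analytic on a neighbourhood of $[-p,p]$ and is multiplied by $(-1)^{d-1}$ under reflection in either endpoint. So it extends to an analytic function on $\R$ with period $4p$. This function continues to a vertical strip of width greater than $4p$ containing no singular points, where it has polynomial growth. Being periodic, it is entire and then constant. But $A(0)>0$ and $A(p)=0$, a contradiction.
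\end{proof}

\section{Sets with one scale}\label{onescale}
The aim of this section is the following.

\begin{propn}\label{one}
For all sufficiently large $k$ there is no orthogonal set with at least $k$ elements whose distances all lie in an interval $[R,R^{1+1/k}]$ with $R\ge k$.
\end{propn}

Suppose that this is false. Let ${}^*\R$ be an ultrapower of $\R$ by a nonprincipal ultrafilter on the natural numbers. It is countably saturated. From a sequence of counterexamples we get an infinite internal orthogonal set $\Lambda\subset{}^*\R^d$ containing $0$, an infinite $R$ and an infinitesimal $\epsilon$ such that all distances in $\Lambda$ lie between $R$ and $R^{1+\epsilon}$.

Let $\cO$ be the ring of elements of ${}^*\R$ bounded by some standard power of $R$, and let $\LL$ be its residue field. This is Robinson's field \cite{LR}. It is real closed, and is complete for the valuation $\ord a$ given by the standard part of $-\log|a|/\log R$. We write $t^\gamma$ for the image of $R^{-\gamma}$, where $\gamma\in\R$. Let $\kappa$ be a maximal subfield of $\{a\in\cO:\ord a\ge0\}$ containing $\R$. It is real closed. We identify it with its image in $\LL$ and with the residue field of $\LL$, and denote residues in $\kappa$ by a bar.

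For $X\in\Lambda$ let $x(X)\in\LL^d$ be the image of $X/R$. These points have distinct residues. By Lemma \ref{phase}(a), for distinct $X,X'$ we have in $\LL$
\begin{equation}\label{exact}
\pi n(X-X')=\sum_{l\ge0}t^{2l-1}\theta_l(x(X)-x(X')).
\end{equation}

We need a class of functions containing such series. For a $\kappa$-algebra $N$ let $N_\LL$ be the completion of $N\otimes_\kappa\LL$, where $\ord\sum c_jg_j=\min\ord c_j$ if the $c_j$ are in $\LL$ and the $g_j\in N$ are linearly independent over $\kappa$. An element with $\ord\ge0$ has a residue in $N$. An injective homomorphism $N\to N'$ induces an injective homomorphism $N_\LL\to N'_\LL$. For an open semialgebraic $V\subset\kappa^e$ let $\cN(V)$ be the ring of Nash functions on $V$, and put $\cH(V)=\cN(V)_\LL$. Connected will mean semialgebraically connected. If $V$ is connected then $\cN(V)$ is a domain, and a Nash function is determined by its Taylor series at one point \cite[Section 8.1]{BCR}. We call $H\in\cH(V)$ a \emph{unit} if $H=t^\gamma H'$, where $\ord H'=0$ and $\bar H'$ has no zero in $V$.

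By a \emph{map} $\psi:V'\to V$ we mean a tuple in $\cH(V')^e$ with $\ord\psi\ge0$ whose residue sends $V'$ into $V$. For $H\in\cH(V)$ we then put
\begin{equation}\label{taylor}
H\circ\psi=\sum_\alpha\big((\partial^\alpha H)\circ\bar\psi\big)\frac{(\psi-\bar\psi)^\alpha}{\alpha!}\in\cH(V').
\end{equation}
This composition is associative and is a continuous ring homomorphism in $H$. A \emph{point} of $V$ is a $y\in\LL^e$ with $\ord y\ge0$ and $\bar y\in V$. Taking $V'=\kappa^0$ in \eqref{taylor} defines $H(y)$. A unit vanishes at no point, and its composition with a map is a unit.

Call a function from an internal subset of $\Lambda$ to $\LL$ \emph{admissible} if it is induced by an internal function with values in $\cO$. The admissible functions on a given set form an $\LL$-algebra, which by saturation is closed under uniform limits. A \emph{family} in $V$ is a tuple $y$ of admissible functions on an infinite internal subset of $\Lambda$ whose values are points of $V$. If $H\in\cH(V)$ then $H(y)$ is admissible. For $H\in\cN(V)$ this follows by extending $H$ to ${}^*\R$ and using Taylor's formula with remainder, and the general case follows by taking limits.

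To \emph{shrink} a family is to restrict it to an infinite internal subset. After shrinking we may assume that a given admissible function has constant valuation and constant sign. Indeed, repeated bisection gives a decreasing sequence of infinite internal sets on which the valuation is confined to intervals closing down on a point of $[-\infty,\infty]$. By saturation their intersection contains an infinite internal set. Consequently, given a finite semialgebraic cover of $V$, we may shrink so that all values of $\bar y$ lie in one member of the cover.

A \emph{refinement} of a family $y$ in $V$ consists of a family $y'$ in some $V'$, with $\dim V'\le\dim V$, and a map $\psi:V'\to V$ such that $\psi(y')$ is a shrinking of $y$. Refinements can be composed. We call $y$ \emph{minimal} if all its refinements have $\dim V'=\dim V$. They are then minimal too. The next lemma is a form of local uniformization, proved by the usual induction on multiplicity (compare \cite{BM,DD}).

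\begin{lemma}\label{uniformization}
Let $y$ be a minimal family in a connected $V\subset\kappa^e$ and let $H\in\cH(V)$ be nonzero. Then there is a refinement such that $H\circ\psi$ is a unit. In particular $H(y)$ is not identically zero.
\end{lemma}
\begin{proof}
We use induction on $e$, the case $e=0$ being clear. We may assume that $\ord H=0$. The nonzero Nash function $\bar H$ divides a nonzero polynomial, namely the constant term of its minimal polynomial. After a linear change of coordinates, which we write as $(z,w)\in\kappa^{e-1}\times\kappa$, this polynomial is monic in $w$. So the order of vanishing of $\bar H$ in the variable $w$ is bounded on $V$. After shrinking, it takes the same value $m$ at all values of $\bar y$. If $m=0$ we remove the zeros of $\bar H$ from $V$ and are done. So it suffices to show that if $m\ge1$ then there is a refinement for which this order is smaller.

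The set on which $\partial_w^{m-1}\bar H=0$ and $\partial_w^m\bar H\ne0$ projects to $\kappa^{e-1}$ by a local Nash diffeomorphism. It is therefore a finite union of graphs of Nash functions on connected open sets \cite[Section 9.3]{BCR}. After shrinking, all values of $\bar y$ lie on the graph of one of these, say $\bar\sigma\in\cN(V')$. Newton's method lifts $\bar\sigma$ to $\sigma\in\cH(V')$ with $\partial_w^{m-1}H(z,\sigma(z))=0$. We refine by replacing $w$ by $w-\sigma(z)$. Now the family is $(z(X),w(X))$ with $\ord w(X)>0$, and the Taylor coefficients
\[
H_a=\frac1{a!}\partial_w^aH(z,0)\in\cH(V')
\]
are such that $H_{m-1}=0$, $\bar H_m$ has no zero, and $\bar H_a$ vanishes at all $\bar z(X)$ for $a<m$.

Any refinement of the family $z(X)$ gives a refinement of $y$, on keeping the last coordinate. So $z(X)$ is minimal. Apply the inductive hypothesis to $H_0,\dots,H_{m-2}$ in turn, each time passing to a connected component. We may then assume that each of these is zero or a unit. Each has positive valuation, since its residue vanishes somewhere. Shrink so that $\ord w(X)$ is a constant $\gamma_1$. This is finite, as otherwise $z\mapsto(z,0)$ would give a refinement of smaller dimension. Put
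\[
\gamma_0=\min_{a\le m-2}\frac{\ord H_a}{m-a}\in(0,\infty],\qquad \gamma=\min\{\gamma_0,\gamma_1\},
\]
and refine by the map $(z,w')\mapsto(z,t^\gamma w')$ on $V'\times\kappa$. The function $t^{-m\gamma}H$ becomes $\sum_at^{(a-m)\gamma}H_aw'^a$, whose residue has the form
\[
\bar H_m(z)w'^m+\sum_{a\le m-2}g_a(z)w'^a .
\]
If $\gamma<\gamma_0$ then all the $g_a$ are zero and $\bar w'(X)\ne0$, so the new order is $0$. If $\gamma=\gamma_0$ then some $g_a$ has no zero. As there is no term in $w'^{m-1}$, the polynomial then has no root of multiplicity $m$, for any $z$. In both cases the order has dropped.
\end{proof}

We also need to transfer Proposition \ref{transcendence} from rays to curves.

\begin{lemma}\label{curves}
Let $I\subset\kappa$ be an open interval containing $0$, with coordinate $u$, and let $\eta:I\to\kappa^d\setminus\{0\}$ be a map. Then
\[
T=\sum_{l\ge0}(t/u)^{2l-1}\,\theta_l\circ\eta\in\kappa((u))_\LL
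\]
is transcendental over $\kappa[[u]]_\LL$.
\end{lemma}
\begin{proof}
We can regard elements of $\kappa((u))_\LL$ as series $\sum_{j\in\Z}b_ju^j$ over $\LL$ with bounded coefficients which tend to zero as $j\to-\infty$. Suppose that $\sum_aH_a(u)T^a=0$, a finite sum in which the $H_a\in\kappa[[u]]_\LL$ are not all zero. Substitute $u=t/s$. The coefficients of $H_a(t/s)$ tend to zero. So after multiplying the relation by a power of $t$ they all have $\ord\ge0$, and the residues of the $H_a(t/s)$ are polynomials $g_a(1/s)$ over $\kappa$, not all zero.

Write $\theta_l\circ\eta=\sum_{j\ge0}\theta_{lj}u^j$. Then $\ord\theta_{lj}\ge0$ and $\bar\theta_{l0}=\theta_l(v)$, where $v=\bar\eta(0)$. The series $T$ becomes $\sum_{l,j}t^j\theta_{lj}s^{2l-1-j}$, with residue $\vartheta_v(s)$. So the relation now holds in the ring of series $\sum b_js^j$ with $\ord b_j\ge0$ and $b_j\to0$ as $j\to-\infty$. Taking residues is a homomorphism from this ring to $\kappa((s))$. Hence $\sum_ag_a(1/s)\vartheta_v(s)^a=0$, contrary to Proposition \ref{transcendence}.
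\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
Choose a refinement $\phi:V\to\kappa^d$, with family $y$, of the family $x$, such that $V$ is connected and of the least possible dimension. Then $y$ is minimal. The Nash map $\bar\phi$ is constant on each of the finitely many components of the set where its derivative is zero. Since the $\bar x(X)$ are distinct, only finitely many $X$ have $\bar y(X)$ in that set. So we can choose $X_1,\dots,X_{d+1}$ in the domain of $y$ such that the derivative of $\bar\phi$ is nonzero at each $\bar y_i$, where $y_i=y(X_i)$. Put $x_i=x(X_i)=\phi(y_i)$.

Remove the fibres $\bar\phi^{-1}(\bar x_i)$ from $V$. After shrinking, $y$ is a minimal family in one component $U$ of what remains. Put
\[
\Theta_i=\sum_{l\ge0}t^{2l-1}\,\theta_l\circ(\phi-x_i)\in\cH(U).
\]
Transfer Proposition \ref{aux} to ${}^*\R$, take $P_i=X_i$, and scale the polynomial so that its largest coefficient has modulus $1$. Using \eqref{exact} we get a nonzero polynomial $F$ over $\LL$ such that $F(\Theta_1,\dots,\Theta_{d+1})$ vanishes on the family $y$. By Lemma \ref{uniformization} it is zero in $\cH(U)$. Taking the product of $F$ over all changes of sign of its variables, we see that the $\Theta_i^2$ are algebraically dependent over $\LL$. Let $i$ be least such that $\Theta_1^2,\dots,\Theta_i^2$ are dependent. Then
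\begin{equation}\label{relation}
\sum_aF_a(\Theta_1^2,\dots,\Theta_{i-1}^2)\,\Theta_i^{2a}=0
\end{equation}
for polynomials $F_a$ over $\LL$ such that some $F_a(\Theta_1^2,\dots,\Theta_{i-1}^2)$ is nonzero. Choose $z\in U$ near which this function is a unit.

We now continue \eqref{relation} to the point $y_i$. There are an open interval $I\supset[0,1]$ in $\kappa$ and a Nash path $\bar\chi:I\to V$ with $\bar\chi(0)=\bar y_i$ and $\bar\chi(1)=z$. To get one, approximate a semialgebraic path by a Nash path \cite[Section 8.8]{BCR} and correct the endpoints by a small linear term. After adding a small vector multiple of $u(1-u)$ and shortening $I$, we may assume that $(\bar\phi\circ\bar\chi)'(0)\ne0$. Let $\psi=\phi\circ(\bar\chi+y_i-\bar y_i)$. Then $\psi(0)=x_i$ and $\bar\psi'(0)\ne0$.

For each $j$ the Nash map $\bar\psi-\bar x_j$ is nonzero at $1$. So it equals $q\zeta$, with $q\in\kappa[u]$ nonzero and $\zeta$ a Nash map having no zero in $I$. As $\theta_l$ is even and homogeneous of odd degree, where $q\neq0$ we have
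\[
(\partial^\alpha\theta_l)(q\zeta)=\operatorname{sgn}(q)\,q^{1-2l-|\alpha|}(\partial^\alpha\theta_l)(\zeta).
\]
The sign does not depend on $l$ or $\alpha$. Let $M$ be the fraction field of $\cN(I)$. It follows from \eqref{taylor} that there is a single $S_j\in M_\LL$ which restricts to
\[
\Big(\sum_{l\ge0}t^{2l-1}\,\theta_l\circ(\psi-x_j)\Big)^2
\]
on every interval where $q$ has no zero. Pulling back \eqref{relation} near $u=1$, and using that restriction is injective, we get
\begin{equation}\label{relation2}
\sum_aF_a(S_1,\dots,S_{i-1})S_i^a=0
\end{equation}
in $M_\LL$, with coefficients that are not all zero.

Embed $M$ in $\kappa((u))$ by expanding at $0$. For $j<i$ we have $\bar\psi(0)\ne\bar x_j$, so $S_j\in\kappa[[u]]_\LL$. On the other hand $\psi-x_i=u\eta$, where $\eta\in\cH(I)^d$ has $\ord\eta\ge0$ and $\bar\eta(0)\ne0$. By homogeneity $S_i=T^2$, with $T$ formed from $\eta$ on a small interval about $0$ as in Lemma \ref{curves}. So \eqref{relation2} contradicts that lemma.
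\end{proof}

\section{Sets with many scales}\label{manyscales}
We turn to sets whose distances grow rapidly.

\begin{propn}\label{many}
For all sufficiently large $k$ there is no orthogonal set $\{X_0,\dots,X_k\}$ with $|X_1-X_0|\ge k$ and $|X_{j+1}-X_0|\ge|X_j-X_0|^k$ for $1\le j<k$.
\end{propn}
\begin{proof}
Otherwise there is an orthogonal sequence $X_0=0,X_1,X_2,\dots$ in ${}^*\R^d$ such that $r_j=|X_j|$ is infinite for $j\ge1$ and $r_{j+1}$ exceeds every standard power of $r_j$. From now on $k$ denotes an index in this sequence. The elements bounded by some $r_j$ form a convex subring of ${}^*\R$. We work in its residue field $\F$, which is real closed and contains $\R$, and we keep the same notation for images in $\F$. The nonstandard integers in the subring have as image a ring $Z\subset\F$ whose nonzero elements have modulus at least $1$.

Implied constants will be elements of $\F$ which do not depend on the indices. The $r_j$ are cofinal in $\F$. So an element of $Z$ which is $O(1/r_k)$ vanishes when $k$ is large, and a fixed element of $\F$ which is $O(1/r_k)$ for all large $k$ is zero.

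Put $v_k=X_k/r_k$, let $\omega_k$ be the derivative of $h$ at $v_k$, and let $Q_k$ be the Hessian form of $h$ there. By our assumption on the curvature, $Q_k(Y)$ is comparable to $|Y\wedge v_k|^2$. For $1\le j<k$ let $N_{jk}=n(X_k)-n(X_k-X_j)\in Z$. Lemma \ref{phase}(a) with $m=2$ and Taylor's formula give
\begin{equation}\label{difference}
\pi N_{jk}=\omega_k(X_j)-\frac{Q_k(X_j)}{2r_k}+O(r_j^3/r_k^2).
\end{equation}

Let $V\subset\F^d$ be the span of all the $X_j$, and choose a basis $B$ of $V$ from among them. For large $k$ let $\lambda_k$ be the linear form on $V$ with $\lambda_k(X_j)=\pi N_{jk}$ for $X_j\in B$. By \eqref{difference},
\begin{equation}\label{close}
\lambda_k=\omega_k|_V+O(1/r_k).
\end{equation}
It follows that $e_{jk}=\lambda_k(X_j)-\pi N_{jk}$ is $O(r_j^2/r_k)$ for all $j<k$.

We claim that $e_{jk}=0$ for all large $k$ and all $j<k$. The span of $\{\lambda_{k'}:k'\ge k\}$ does not depend on $k$ once $k$ is large. The coordinates of $\lambda_k/\pi$ with respect to $B$ lie in $Z$ and are $O(1)$. So for any $m>k$ Cramer's rule gives a relation $D\lambda_k=\sum D_{k'}\lambda_{k'}$, involving at most $d$ indices $k'\ge m$, whose coefficients lie in $Z$ and are $O(1)$, with $D\ne0$. Then $De_{jk}-\sum D_{k'}e_{jk'}$ lies in $\pi Z$ and is $O(r_j^2/r_k)$, so it is zero when $k$ is large. Hence $e_{jk}=O(r_j^2/r_m)$. As $m$ was arbitrary, the claim follows.

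Now \eqref{difference} and \eqref{close} give $Q_k(X_j)=O(r_j)$, so that $v_k=\pm v_j+O(r_j^{-1/2})$. By \eqref{close} we have $\lambda_k=\pm\lambda_j+O(r_j^{-1/2})$, and so $\lambda_k=\pm\lambda_j$ for large $j<k$. We pass to a subsequence, keeping $X_0$ and $V$, along which $\lambda_k$ is a fixed form $\lambda$. By the claim, $\lambda(X_j)\in\pi Z$ for all $j$.

Consider the map sending a unit vector in $V$ to the restriction to $V$ of the derivative of $h$ at that vector. Its image is closed. It has a Lipschitz inverse, because
\[
\langle\nabla h(v)-\nabla h(v'),v-v'\rangle\ge c|v-v'|^2
\]
for all unit vectors $v,v'$, with some $c>0$. So by \eqref{close} $\lambda$ is the image of a unit vector $v\in V$, and $v_k=v+O(1/r_k)$. Write $X_k=s_kv+Y_k$ with $\lambda(Y_k)=0$. Then $s_k=r_k+O(1)$ and $Y_k=O(1)$, while $s_0=0$ and $Y_0=0$. Let $Q$ be the Hessian form of $h$ at $v$. It has rank $d-1$ and is positive definite on $\ker\lambda$. For $0\le j<k$, Lemma \ref{phase}(a) gives
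\[
\pi n(X_k-X_j)-\lambda(X_k-X_j)=\frac{Q(Y_k-Y_j)+2\theta_1(v)}{2(s_k-s_j)}+O(1/r_k^2).
\]
The left side lies in $\frac\pi4Z$ and the right side is $O(1/r_k)$. So both vanish for large $k$, and
\begin{equation}\label{equilateral}
Q(Y_k-Y_j)=-2\theta_1(v)+O(1/r_k).
\end{equation}
By \eqref{equilateral} the Gram determinant of $Y_k,\dots,Y_{k+d-1}$ with respect to $Q$ is $(d+1)(-\theta_1(v))^d+O(1/r_k)$. This determinant is zero, and so $\theta_1(v)=0$. But then $Y_j=Y_k-(Y_k-Y_j)=O(r_k^{-1/2})$ for all large $k$, so $Y_j=0$ for every $j$.

Thus $X_k=s_kv$ and $\pi n(X_k)=\lambda(X_k)=h(X_k)$ for large $k$. By Lemma \ref{phase}(a),
\[
\sum_{1\le l<m}\theta_l(v)s_k^{1-2l}=O_m(s_k^{1-2m})
\]
for every $m$. By induction $\theta_l(v)=0$ for all $l\ge1$. So $\vartheta_v(s)=h(v)/s$, contrary to Proposition \ref{transcendence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $k\ge3$ for which Propositions \ref{one} and \ref{many} both apply, and suppose that there are arbitrarily large finite orthogonal sets. Since $\hat K(0)\ne0$, their distances are bounded below by a positive constant. Passing to subsets, we get arbitrarily large orthogonal sets with all distances at least $k$. In such a set give the pair $\{X,X'\}$ the colour
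\[
\left\lfloor\frac{\log\log|X-X'|}{\log(1+1/k)}\right\rfloor .
\]
By Proposition \ref{many} there is an $M$, depending only on $k$, such that the pairs containing any given point have at most $M$ colours. If the set is large enough we can therefore choose points $X_1,\dots,X_{kM+1}$ successively so that, for $i<j$, the colour of $\{X_i,X_j\}$ depends only on $i$. Looking at the last point, we see that at most $M$ colours occur. So there are $k$ points all of whose pairs have the same colour. If $R$ is their least distance then all their distances lie in $[R,R^{1+1/k}]$, contrary to Proposition \ref{one}.
\end{proof}

\section{Analytic examples}\label{examples}
It remains to prove Theorem \ref{analytic}. Let $\mathcal B$ be the Banach space of even real functions on the unit sphere whose expansions $f=\sum Y_l$ in spherical harmonics satisfy $\|f\|=\sum e^l\sup|Y_l|<\infty$. It contains the even polynomials, consists of real analytic functions and embeds continuously in each $C^m$. We extend its elements homogeneously of degree one. If $\|f\|$ is less than a suitable $\epsilon_0$ then $h_f(\xi)=|\xi|+f(\xi)$ is the support function of an oval $K_f$ with analytic boundary. For fixed $\xi$ the map $f\mapsto\hat K_f(\xi)$ is $C^1$, with derivative
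\begin{equation}\label{variation}
g\mapsto\int_{\partial K_f}g(N(x))\cos\langle\xi,x\rangle\,d\sigma(x),
\end{equation}
where $N$ is the outer unit normal and $\sigma$ is surface measure.

Call a pair $(f,\Xi)$ \emph{regular} if $\|f\|<\epsilon_0$ and $\Xi$ is a finite set of zeros of $\hat K_f$ such that the functions $\cos\langle\xi,\cdot\rangle$, $\xi\in\Xi$, are linearly independent on $\partial K_f$.

\begin{lemma}\label{step}
Let $(f,\Xi)$ be regular, let $k\ge2$ and let $\delta>0$. Then there are a regular pair $(f',\Xi')$ and distinct points $X_1,\dots,X_k$ such that $\|f'-f\|<\delta$ and $\Xi'$ contains $\Xi$ and all $X_i-X_j$ with $i<j$.
\end{lemma}
\begin{proof}
Choose $k$ points whose $M=\binom k2$ differences $\eta_1,\dots,\eta_M$ are pairwise non-proportional. The linear forms \eqref{variation}, for $\xi\in\Xi$, are given by linearly independent, absolutely continuous, even measures on the sphere. The forms $g\mapsto g(\eta_a)$ are given by even atomic measures with disjoint supports. So all these forms together are linearly independent on even polynomials. By the inverse function theorem there are $\epsilon>0$ and a continuous family $f_y$, for $y\in[-\epsilon,\epsilon]^M$, with $f_y-f$ in a fixed finite-dimensional space of even polynomials, such that $f_0=f$ and
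\[
\hat K_{f_y}(\xi)=0\quad(\xi\in\Xi),\qquad h_{f_y}(\eta_a)=h_f(\eta_a)+y_a\quad(1\le a\le M).
\]
Decreasing $\epsilon$, we may assume that $\|f_y-f\|<\delta$ and that $(f_y,\Xi)$ is regular for all $y$.

By stationary phase, as $\rho\to\infty$ we have, uniformly in $y$,
\[
\rho^{\frac{d+1}2}\hat K_{f_y}(\rho\eta_a)=C_a(y)\cos\Big(\rho h_f(\eta_a)+\rho y_a-\frac{\pi(d+1)}4\Big)+O(1/\rho),
\]
where $C_a$ is positive and continuous. For large $\rho$ we can choose, for each $a$, an interval of length $\pi/\rho$ in $[-\epsilon,\epsilon]$ at whose endpoints $y_a$ the cosine equals $1$ and $-1$. The Poincar\'e--Miranda theorem, applied to the product of these intervals, gives a $y$ such that $\hat K_{f_y}(\rho\eta_a)=0$ for all $a$.

Put $f'=f_y$ and $\Xi'=\Xi\cup\{\rho\eta_1,\dots,\rho\eta_M\}$. To check regularity, consider the Gram matrix in $L^2(\partial K_{f'})$ of the cosines with frequencies in $\Xi'$. The block belonging to $\Xi$ is positive definite, uniformly in $y$. The Fourier transform of surface measure tends to zero at infinity, also uniformly in $y$. So the remaining diagonal entries are $\frac12\sigma(\partial K_{f'})+o(1)$, and all other entries outside that block are $o(1)$. The matrix is therefore nonsingular when $\rho$ is large.
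\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
Let $0<\epsilon<\epsilon_0$. Starting from $(0,\emptyset)$, apply Lemma \ref{step} for $k=2,3,\dots$ with $\delta=2^{-k}\epsilon$. The resulting functions converge in $\mathcal B$ to some $f$ with $\|f\|<\epsilon$. A frequency introduced at one stage is a zero at all later stages, and so is a zero of $\hat K_f$. Hence $K_f$ has an orthogonal set of size $k$ for every $k$.
\end{proof}

\end{document}
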